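\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\alg}[1]{\underline{\sf #1}}

\title{Computing Torsion Points on Curves in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a curve of genus $g\ge 2$ over a number field, given by a plane equation, and let $D$ be a divisor of degree $e\ge1$. By the Manin--Mumford theorem, $eP-D$ is torsion in the Jacobian for only finitely many algebraic points $P$ of $C$. We give a deterministic algorithm that finds all these points in time polynomial in the bit length of the input. The genus and the number field are part of the input, and no unproved hypothesis is used.
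\end{abstract}

Let $K$ be a number field and $C/K$ a smooth projective curve of genus $g\ge2$ with Jacobian $J$. For a $K$-rational divisor $D$ of degree $e\ge1$, the \emph{torsion points} of $(C,D)$ form the set
$$T=\{P\in C(\overline K):\ [eP-D]\text{ has finite order in }J\}.$$
When $D$ is a point, $T$ is its torsion packet. Raynaud \cite{Ray} proved that $T$ is finite, as conjectured by Manin and Mumford. Building on work of Coleman \cite{Col85,Col87} and Buium \cite{Bui}, Poonen \cite{Poo} gave a $p$-adic algorithm that computes $T$, and implemented it in genus $2$. Rojas \cite{Roj} records that its running time appears to be polynomial for fixed genus but that this had not been proved. We know of no later proof, for this or any other algorithm. We obtain a polynomial bound in which the genus is allowed to vary.

\begin{defi}
The \emph{input} consists of $K$, an absolutely irreducible $F\in\mathcal O_K[x,y]$ that is monic of degree $d$ in $y$ and defines $C$, and the divisor $D$. A point of $C$ is given by its $x$-coordinate and the singular part of a Puiseux expansion. Polynomials are written densely and multiplicities in unary. We use the following notation.
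\begin{itemize}
\item $\ell$ is the bit length of the input, and $\Delta(x)$ is the discriminant of $F$ in $y$.
\item $h$ is the absolute logarithmic height, with $h(\infty)=0$. The \emph{height} of an effective divisor $E=\sum P_i$ is $\hgt E=\sum h(x(P_i))$.
\item $O$ is a point of $C$ above a small integer that is not a root of $\Delta$. We enlarge $K$ so that $O$ is rational.
\item For $z\in J(\overline K)$, let $k\le g$ be least such that $z+kO$ is effective. The unique effective divisor $E_z$ in this class is the \emph{reduced divisor} of $z$.
\end{itemize}
\end{defi}

Any plane model takes this form after a linear change of variables and a scaling. All constants in $O(1)$ are absolute, and the algorithms use the resulting bounds as fixed polynomials.

\begin{thm}\label{main}
Algorithm \alg{TorsionPoints} computes $T$ deterministically in $\ell^{O(1)}$ bit operations.
\end{thm}

We keep Poonen's plan: sieve modulo $p$, lift, and verify. Each stage meets an obstacle when the genus grows.

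\medskip
\textbf{Problem 1}. Buium's intersection in the $p$-jet space of $J$ gives the bound $p^{O(g)}g!$ for the number of residue classes to examine. Yu, Yuan and Zhou \cite{YYZ} have shown that $\#T\le 3.2\cdot10^{11}g^{17/3}$, but a count does not locate the points, and we do not use it. A point of $T$ may have large residue degree, so we cannot enumerate the points of $C$ over its residue field either. We show that the jet equations can be reduced to two unknowns over the curve. The \emph{admissible} primes, defined in Section 1.2, are primes of good reduction, and the $i$th one is $(\ell i)^{O(1)}$.

\begin{thm}\label{sieve}
Let $p$ be admissible. Then $\#T\le(\ell p)^{O(1)}$. Algorithm \alg{Sieve} yields, in time $(\ell p)^{O(1)}$, a nonzero polynomial $G$ over the residue field such that, for every $P\in T$, the coordinate $x(P)$ reduces to $\infty$ or to a root of $G\Delta$.
\end{thm}

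\textbf{Problem 2}. To recognise a point from a $p$-adic approximation we need to bound its height. Our bound on its order is exponential, so the height bound can depend on the order only logarithmically. For the modular curves $X_1(5l)$, polynomial height bounds for certain torsion divisors were obtained in \cite{EC} from estimates for Green functions. We treat all curves by applying Bost's lower bound for the Faltings height to a cyclic cover.

\begin{thm}\label{height}
If $z\in J(\overline K)$ has order $N$, then $\hgt E_z\le \ell^{O(1)}(1+\log N)$.
\end{thm}

\textbf{Problem 3}. The vanishing of $p$-adic integrals to finite precision does not prove that a point is torsion. As in Trager's integration algorithm \cite{Tra}, reduction modulo $p$ gives a multiple $N$ of the possible order. Combot \cite{Com} computes $Nz$ on superelliptic curves by repeated doubling of reduced divisors. He observes that coefficient growth spoils the bit complexity, and that a bound of Nagell--Lutz type would repair it. Theorem \ref{height} supplies such a bound.

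\begin{thm}\label{test}
Given a divisor of degree $0$ over a finite extension of $K$, with class $z$, and an integer $N\ge1$, algorithm \alg{TorsionTest} decides whether $Nz=0$ in time polynomial in $\ell$, $\log N$ and the size of the divisor and its field.
\end{thm}

\section{Sieving Modulo $p$}

\subsection{Riemann--Roch spaces}

We first record the cost of Coates's construction \cite{Coa}. The height of a polynomial means the affine height of its vector of coefficients.

\begin{prop}\label{RR}
Let $E_1,E_2$ be effective divisors over $\overline K$ of degree at most $n$ and height at most $H$.
\begin{enumerate}
\item[(a)] The space $\mathcal L(E_1-E_2)$ has a basis of functions $u(x,y)/q(x)$, where $u,q$ have degree $(\ell n)^{O(1)}$ and height $(\ell n)^{O(1)}(H+1)$.
\item[(b)] If this space has dimension $1$, the effective divisor equivalent to $E_1-E_2$ has height $(\ell n)^{O(1)}(H+1)$.
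\item[(c)] If $E_1,E_2$ are rational over a given number field, a basis and the divisors of its elements can be computed in polynomial time.
\end{enumerate}
\end{prop}

\begin{proof}
Take $q=\Delta\prod(x-x(P))$, the product being over the points of $E_1$ with $x(P)\ne\infty$. For $f\in\mathcal L(E_1-E_2)$ the function $qf/\Delta$ is integral over $\overline K[x]$. Hence $qf$ is a polynomial $u$ with $\deg_yu<d$. Its poles at infinity have order $(\ell n)^{O(1)}$. Expressing the coefficients of $u$ as traces against the dual basis of $1,y,\dots,y^{d-1}$ gives the same bound for $\deg_x u$.

Membership of $u/q$ in $\mathcal L(E_1-E_2)$ is a linear system. It says that $(\ell n)^{O(1)}$ initial Puiseux coefficients of $u$ vanish at points above $\infty$, the roots of $q$, and $x(E_2)$. By the quantitative Eisenstein theorem \cite[Theorem 6.3]{BB}, the $k$th coefficient of an expansion of $y$ at $x=a$ has height $(\ell k)^{O(1)}(h(a)+1)$. Cramer's rule gives (a).

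In (b), a point of the effective divisor lies in $E_1$, above $\infty$, or above a root of $\operatorname{Res}_y(u,F)$. For (c), Puiseux expansions \cite{Chi,Wal} and factorisations \cite{Len} over number fields take polynomial time. We impose the conditions at one point in each Galois orbit, and find the divisor of a function by factoring this resultant and $q$.
\end{proof}

Let $Z$ be the reduced divisor above $\infty$ and the roots of $\Delta$. The system $|D+2gO|$ has no base point, so we can find a member disjoint from $Z$. Replacing $D$ by an equivalent divisor, we assume from now on that $D=\sum n_QQ$ is disjoint from $Z$.

We also compute a basis $1,u_1,\dots,u_r$ of $\mathcal L(2gZ)$, a basis $\omega=(\omega_1,\dots,\omega_g)^t$ of holomorphic forms, and forms $\eta=(\eta_1,\dots,\eta_g)^t$. We choose $\eta$ so that the $\omega_i,\eta_i,\dd u_i$ are a basis of the forms with polar divisor at most $(2g+1)Z$ and no residues. Write $\omega=\beta\,\dd x$.

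\subsection{The Frobenius matrix}

\begin{defi}
A prime $p$, together with a prime $\mathfrak p\mid p$ of $K$, is \emph{admissible} if the following hold.
\begin{itemize}
\item $p>\max(d,2g+1)$, and $p$ divides neither $e$ nor the discriminant of the polynomial defining $K$.
\item The leading coefficient of $\Delta$ is a $\mathfrak p$-unit. The roots of $\Delta$ and the distinct $x$-coordinates in $D$ are integral and remain distinct modulo $\mathfrak p$.
\item Written on the monomials $x^iy^j/\Delta^n$ with $j<d$, the functions $u_i$ and the forms $\omega_i,\eta_i,\dd u_i$ are $\mathfrak p$-integral, and these forms are independent modulo $\mathfrak p$.
\end{itemize}
\end{defi}

Apart from small primes, this excludes only the divisors of a computable integer of length $\ell^{O(1)}$. Fix an admissible prime and a compatible embedding $\overline K\subset\overline{\Q}_p$. Let $W$ be the completion of $\mathcal O_K$, with residue field $\F_q$. Let $W_m$ be its unramified extension of degree $m$, let $\overline W=\bigcup W_m$, and let $\sigma$ be the Frobenius automorphism of $\overline W$.

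By Abhyankar's lemma \cite[XIII, \S5]{SGA}, the normalisation $\mathcal C$ of $\mathbb P^1_W$ in $C$ is smooth, and the closure of $Z$ is \'etale over $W$. Its complement is
$$U=\operatorname{Spec}R,\qquad R=W[x,y,1/\Delta]/(F).$$
The points of $D$ lie in $U(\overline W)$. Since $1,\dots,2g$ are units and $H^1(\mathcal O(2gZ))=0$, the classes of $\omega,\eta$ form a basis of $H^1_{\rm dR}(\mathcal C/W)$. Let $\varphi$ be the $\sigma$-linear lift of Frobenius to the completion $\widehat R$ with $\varphi(x)=x^p$.

The next proposition is in the line of Kedlaya's algorithm \cite{Ked,BT}. We include a proof because we need integrality.

\begin{prop}\label{frob}
There are $g\times g$ matrices $A,B,A',B'$ over $W$ and overconvergent vectors $\ff,\ff'\in\widehat R^g$ such that
\begin{equation}\label{eqfrob}
\varphi^*\omega=p(A\omega+B\eta+\dd\ff),\qquad \varphi^*\eta=A'\omega+B'\eta+\dd\ff',
\end{equation}
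and $\Pi=\left(\begin{smallmatrix}A&B\\A'&B'\end{smallmatrix}\right)$ is invertible over $W$. Modulo $p^M$, the vectors $\ff,\ff'$ have poles of order $(\ell p)^{O(1)}M$ along $Z$. The matrices, and the vectors up to additive constants, can be computed modulo $p^M$ in time $(\ell pM)^{O(1)}$.
\end{prop}

\begin{proof}
The crystalline Frobenius of $H^1_{\rm dR}(\mathcal C/W)$ is computed on \v Cech--de Rham cocycles by local lifts of Frobenius, one of which we take to be $\varphi$ \cite{BO}. The pullback of a global form by any lift is divisible by $p$. So is the Taylor series comparing two lifts, since $p>2$. Thus the cocycle representing the image of $\omega_i$ is $p$ times an integral cocycle. Restricting to $U$ gives \eqref{eqfrob} with $\ff,\ff'\in\widehat R^g$. By Poincar\'e duality the determinant of Frobenius has valuation $g$, so $\Pi$ is invertible.

In what follows $\gamma=(\ell p)^{O(1)}$. We have
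$$1/\varphi(\Delta)=\sum_{k\ge0}(\Delta^p-\varphi(\Delta))^k/\Delta^{p(k+1)},$$
and the $k$th term is divisible by $p^k$. Put $\varphi(y)=y^p+w$. As $F_y$ is a unit of $R$, the equation $F^\sigma(x^p,y^p+w)=0$ takes the form
$$w=pG_0+pG_1w+\sum_{j\ge2}G_jw^j,$$
with $G_j\in R$ of pole order at most $\gamma$. Successive substitution gives $w=\sum_{k\ge1}p^kw_k$, where by induction $w_k$ has pole order at most $(2k-1)\gamma$.

After enlarging $\gamma$, the forms $\varphi^*\omega/p$ and $\varphi^*\eta$ therefore have pole order at most $\gamma M$ modulo $p^M$, and are computable in polynomial time. In a local parameter $t$ along $Z$, the coefficient of $t^{-j-1}$ in $\dd\ff$ or $\dd\ff'$ then has valuation at least $j/\gamma-1$. Integrating this term loses at most $\log_pj$ digits. This proves the pole bound and overconvergence.

Modulo $p^M$, equation \eqref{eqfrob} is now a linear system of polynomial size, in unknown matrices and functions of pole order at most some $n=(\ell pM)^{O(1)}$. The difference of two solutions gives $\vartheta+\dd u\equiv0$, with $\vartheta$ in the span of $\omega,\eta$. Put $M'=M-\lfloor\log_pn\rfloor$. Comparing polar parts shows that $u$ has pole order at most $2g$ modulo $p^{M'}$. It is thus a combination of $1,u_1,\dots,u_r$. By admissibility, $\vartheta\equiv0$ and $u$ is constant modulo $p^{M'}$. Raising the working precision polynomially gives the result.
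\end{proof}

\subsection{Coleman integrals}

For $P\in U(\overline W)$, viewed as a map $\widehat R\to\overline W$, put $P^\varphi=\sigma^{-1}\circ P\circ\varphi$. This point has the same reduction as $P$, and
$$\sigma\bigl(x(P)-x(P^\varphi)\bigr)=\sigma(x(P))-x(P)^p=p\,\delta(P),\qquad\delta(P)\in\overline W.$$
We use Coleman's integral \cite{Col85}. It is linear, additive in the endpoints, Galois equivariant, and satisfies $\int_Q^P\dd u=u(P)-u(Q)$. Within a residue disc it is given by termwise integration. Moreover
$$\int_Q^P\varphi^*\vartheta=\sigma\int_{Q^\varphi}^{P^\varphi}\vartheta,$$
and the integral of a holomorphic form over a torsion divisor is zero. Set
$$\theta=\binom\omega\eta,\quad \MM=\begin{pmatrix}pA&pB\\A'&B'\end{pmatrix},\quad
I(P)=\frac1e\sum_Qn_Q\int_Q^P\theta,\quad c(P)=\binom{p\ff(P)}{\ff'(P)}+\sigma\int_{P^\varphi}^P\theta.$$
The vector $\frac1e\sum n_Qc(Q)$ is Galois invariant and lies in $pW^g\times W^g$. We choose the constants in $\ff,\ff'$ so that it vanishes. The sum can be computed as one trace for each Galois orbit in $D$. Let $N_m=\#J(\F_{q^m})$.

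\begin{prop}\label{coleman}
For $P\in U(W_m)$ we have
\begin{equation}\label{eqI}
\sigma I(P)-\MM I(P)=c(P),
\end{equation}
and $N_mI(P)$ is integral. Both $N_m$ and $I(P)$ modulo $p^M$ can be computed in time $(\ell pmM)^{O(1)}$. If $P\in T$, the first $g$ coordinates of $I(P)$ vanish.
\end{prop}

\begin{proof}
Split the path from $Q$ to $P$ at $Q^\varphi$ and $P^\varphi$. By \eqref{eqfrob},
$$\sigma\int_Q^P\theta=\MM\int_Q^P\theta+c(P)-c(Q).$$
Averaging over $D$ gives \eqref{eqI}.

Let $p^k=q^m$, so that $\sigma^k$ fixes $I(P)$. Iterating \eqref{eqI} shows that $(1-\MM_k)I(P)$ is an explicit integral vector, where $\MM_k=\sigma^{k-1}(\MM)\cdots\sigma(\MM)\MM$. This is the matrix of the $q^m$-Frobenius, so
$$\det(1-\MM_k)=N_m\le(1+q^{m/2})^{2g}.$$
Polynomial precision thus determines $N_m$, and solving for $I(P)$ loses at most $v_p(N_m)$ digits. The last assertion holds because $eP-D$ is torsion.
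\end{proof}

\subsection{Elimination}

A superscript $(p)$ denotes the entrywise $p$th power. In this subsection's algorithm, $B^+$ is any matrix with $BB^+B=B$.

\medskip
\noindent\alg{Sieve}\\
\textsf{Input:} An admissible prime $p$ and an integer $M\ge0$.\\
\textsf{Output:} A nonzero polynomial $G\in\F_q[x]$.
\begin{enumerate}
\item Compute $\Pi,\ff,\ff'$ modulo $p^{M+2}$.
\item Compute the smallest module $\Lambda\subset W^g$ of row vectors that contains $p^MW^g$ and the rows of $B$, and is stable under $v\mapsto\sigma(v)B'$. Let the rows of $S$ be a basis of $\Lambda$.
\item Replace $\eta,\,B,\,A',\,B',\,\ff'$ by $S\eta,\ BS^{-1},\ \sigma(S)A',\ \sigma(S)B'S^{-1},\ \sigma(S)\ff'$. Reduce modulo $p$ and form the system, in unknowns $\delta$ and $Y=(Y_1,\dots,Y_g)^t$,
\begin{equation}\label{sys}
BY+\ff+\delta\beta^{(p)}=0,\qquad Y^{(p)}=B'Y+\ff'.
\end{equation}
\item If $\operatorname{rank}B\le g-2$, choose independent rows $b_1,b_2$ with $b_iB=0$, and keep only the equations $b_i\ff+\delta\, b_i\beta^{(p)}=0$. Otherwise let $v$ span $\ker B$ (possibly $v=0$), and substitute $Y=-B^+(\ff+\delta\beta^{(p)})+wv$ in \eqref{sys}.
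\item Return a nonzero $G\in\F_q[x]$ in the ideal generated by these equations in $(R/p)[\delta,w]$.
\end{enumerate}

By the definition of $\Lambda$, the new matrices in step 3 are integral. They satisfy \eqref{eqfrob}, and $\det\Pi$ is multiplied by the unit $\sigma(\det S)/\det S$. So modulo $p$ the matrix $\Pi$ is still invertible, and
\begin{equation}\label{diff}
\dd\ff=\beta^{(p)}x^{p-1}\dd x-A\omega-B\eta,\qquad \dd\ff'=-A'\omega-B'\eta.
\end{equation}
Let $\mathcal K$ be the function field of $\mathcal C$ over $\overline{\F}_p$. The next proof differentiates the Frobenius equations, a device that goes back to Raynaud and Coleman.

\begin{prop}\label{nosol}
The equations of step 4 have no common solution in an algebraic closure of $\mathcal K$.
\end{prop}

\begin{proof}
We use two facts. A nontrivial linear combination of the $\beta_i^p$ with constant coefficients is a nonzero $p$th power in $\mathcal K$. The ratio of two independent holomorphic forms is not a $p$th power, because its degree lies between $1$ and $2g-2<p$.

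Suppose first that $\operatorname{rank}B\le g-2$. A common solution gives
$$(b_1\ff)(b_2\beta^{(p)})=(b_2\ff)(b_1\beta^{(p)}).$$
Differentiating with \eqref{diff}, we get
$$(b_1A\omega)(b_2\beta^{(p)})=(b_2A\omega)(b_1\beta^{(p)}).$$
The rows $b_1A,b_2A$ are independent, since $(A\ B)$ has rank $g$ and $b_iB=0$. This contradicts the two facts.

In the other case we show that \eqref{sys} has no solution. Suppose $(Y,\delta)$ is one, and let $\mathcal K'=\mathcal K(Y,\delta)$. The space of differentials of $\mathcal K'$ over $\overline{\F}_p$ has dimension $1$ and is spanned by $\dd x,\dd\delta$ and the $\dd Y_i$. The extension may be inseparable, so $\dd x$ may vanish in it. Put $\xi=x^{p-1}\dd x+\dd\delta$. Differentiating \eqref{sys} gives
$$\Pi\binom{\omega}{\eta-\dd Y}=\binom{\beta^{(p)}\xi}{0}.$$
If $\xi=0$, then $\omega=0$, so $\dd x=0$. It follows that $\dd\delta=0$ and $\dd Y=\eta=0$, which is impossible. Hence $\xi\ne0$.

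Let $A^\sharp$ be the upper left block of $\Pi^{-1}$, so that $\omega=A^\sharp\beta^{(p)}\xi$. If $A^\sharp\ne0$, the right side is nonzero. Then $\beta$ is proportional to $A^\sharp\beta^{(p)}$, and $\beta_1/\beta_2$ is a $p$th power in $\mathcal K$, a contradiction.

If $A^\sharp=0$, then $B'=0$ and both $B$ and $A'$ are invertible. So $Y^{(p)}=\ff'$, and the $p$th power of the first equation in \eqref{sys} reads
$$B^{(p)}\ff'+\ff^{(p)}+\delta^p\beta^{(p^2)}=0.$$
Thus $\delta^p\in\mathcal K$. Differentiating in $\mathcal K$ gives $B^{(p)}A'\omega=\beta^{(p^2)}\dd(\delta^p)$. Again $\beta_1/\beta_2$ is a $p$th power, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}]
\emph{Cost.} Step 2 builds an increasing chain of modules of length at most $gM$. As $p^MS^{-1}$ is integral, the precision suffices for step 3. Step 4 gives at most $2g$ equations of degree at most $p$ in at most two unknowns. Their coefficients have pole order $(\ell p)^{O(1)}$, whatever $M$ is.

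By Proposition \ref{nosol} and the effective Nullstellensatz \cite{Kol}, the constant $1$ is a combination of these equations with multipliers of degree at most $p^2$ over $\F_q(x)[y]/(F)$. This is a linear system of size $(\ell p)^{O(1)}$ over $\F_q(x)$. Solving it and clearing denominators gives $G$. So \alg{Sieve} takes time $(\ell p(M+1))^{O(1)}$, and $\deg G\le(\ell p)^{O(1)}$ \emph{independently of $M$}.

\emph{Correctness.} Let $P\in T\cap U(W_m)$ with $v_p(N_m)\le M$, and write $I(P)=(0,Y)$. We have $\int_{P^\varphi}^P\theta\equiv0$ modulo $p$, and
$$\sigma\int_{P^\varphi}^P\omega\equiv p\,\delta(P)\beta(P)^{(p)}\pmod{p^2}.$$
With the matrices before step 3, equation \eqref{eqI} therefore gives
$$BY+\ff(P)+\delta(P)\beta(P)^{(p)}\in p\overline W^g,\qquad \sigma Y-B'Y-\ff'(P)\in p\overline W^g.$$
The vector $Y$ itself need not be integral, which is the reason for step 2. The rows $v\in W^g$ with $vY$ integral form a module. It contains the rows of $B$, and it contains $p^MW^g$ by Proposition \ref{coleman}. It is stable under $v\mapsto\sigma(v)B'$ because
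$$\sigma(v)B'Y=\sigma(vY)-\sigma(v)(\sigma Y-B'Y).$$
Hence $SY$ is integral, and $(SY,\delta(P))$ reduces to a solution of \eqref{sys} at the reduction of $P$. So $G(x(P))\equiv0$ modulo $p$.

\emph{Choice of $M$.} We use Coleman's theorem \cite[Corollary 20.2]{Col87}. It states that on a curve of genus $g\ge2$ with good reduction over an absolutely unramified base, with $p>2g$, a point whose differences with all its conjugates are torsion is unramified. Thus $T\subset\mathcal C(\overline W)$. The kernel of reduction on $J(\overline W)$ is torsion-free, since $p>2$. So distinct points of $T$ have distinct reductions.

Any finite subset of $T$ lies in some $\mathcal C(W_m)$. Taking $M=v_p(N_m)$, we see that it has at most $d(\deg G+\deg\Delta+1)$ points. This is bounded by some $n=(\ell p)^{O(1)}$ that does not depend on $M$, so $\#T\le n$. As $T$ is Galois stable, each of its points lies in $\mathcal C(W_m)$ for some $m\le n$. Running \alg{Sieve} with $M=v_p(N_1\cdots N_n)=(\ell p)^{O(1)}$ proves the theorem.
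\end{proof}

\section{Heights of Torsion Classes}

\subsection{Differentials on a cyclic cover}

Let $z$ have order $N\ge2$. Let $C'\to C$ be the associated connected \'etale $\mu_N$-cover, of genus $g'=N(g-1)+1$. Its holomorphic forms split into eigenspaces $V_j$, $j\in\Z/N$, of dimensions $r_j\in\{g-1,g\}$. With a suitable labelling, the divisor of a nonzero $s\in V_j$ is the pullback of an effective divisor $E(s)$ on $C$ in the class $[\dv\dd x]+jz$.

Fix a positive integer $a$, with $\log a=\ell^{O(1)}$, at distance at least $1$ from the roots of $\Delta$ in every complex embedding. Choose a number field $L$ over which $\mu_N$, the cover and all its points above $x=a$ are rational, and over which the Jacobian $J'$ of $C'$ has semistable reduction.

Let $\mathcal E\subset H^0(C',\Omega^1)$ be the lattice of invariant differentials of the N\'eron model of $J'$. It defines norms $\|\cdot\|_v$ at the finite places. At infinite places put $\|s\|_v^2=\frac i2\int s\wedge\bar s$. For $s\ne0$ set
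$$\lambda(s)=\frac1{[L:\Q]}\sum_v[L_v:\Q_v]\log\|s\|_v.$$
By semistability these definitions are unchanged when $L$ grows, so $\lambda$ is defined on forms over $\overline K$.

\begin{prop}\label{key}
There is a number $c_0\ge0$ with $c_0\le\ell^{O(1)}(1+\log N)$ such that every nonzero $s\in V_j$ over $\overline K$ satisfies
$$0\le\hgt E(s)\le d\,\lambda(s)+c_0.$$
\end{prop}

\begin{proof}
Choose one point of $C'$ above each of the $d$ points of $C$ with $x=a$. With $X=x-a$, expand $s$ at these points as $s_i(X)\dd X$, where $s_i=\sum_k s_{ik}X^k$ for $1\le i\le d$.

At an infinite place, the disc $|X|<1$ lifts to an embedded disc in $C'$. Integrating over it gives
\begin{equation}\label{arch}
|s_{ik}|_v\le\sqrt{k+1}\,\|s\|_v.
\end{equation}
At a finite place we claim, with $b=N^2\Delta(a)^2$, that
\begin{equation}\label{fin}
|s_{ik}|_v\le|b|_v^{-k-1}\|s\|_v.
\end{equation}
Let $\mathcal O$ be the completed valuation ring and $\pi$ a uniformiser. We may assume $\|s\|_v=1$. Let $(a,y_0)$ be the point of $C$ under consideration. Since $F_y(a,y_0)$ divides $\Delta(a)$ in $\mathcal O$, the substitution $x=a+\Delta(a)^2t$, $y=y_0+\Delta(a)w$ turns $F=0$ into an equation with a solution $w\in t\mathcal O[[t]]$. Also $\Delta(x)$ becomes a unit of $\mathbb A=\mathcal O[[t]][1/\pi]$. We obtain a morphism $\operatorname{Spec}\mathbb A\to C$.

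The ring $\mathbb A$ is factorial. So the pullback of $C'$ is given by the $N$th root of a unit, which we write as $\epsilon(1+tu)$ with $\epsilon\in L_v^*$ and $u\in\mathcal O[[t]]$. The fibre at $t=0$ is split, so $\epsilon$ is an $N$th power. Now $(1+N^2t)^{1/N}\in\Z[[t]]$. After replacing $t$ by $N^2t$, the morphism therefore lifts to $\operatorname{Spec}\mathbb A\to C'$ through the chosen point. Under this lift $X=bt$, and $s$ pulls back to $b\,s_i(bt)\,\dd t$ with $b\,s_i(bt)\in\mathbb A$.

The localisation $\mathcal O[[t]]_{(\pi)}$ is a discrete valuation ring of ramification index one over $\mathcal O$, with separable residue extension. N\'eron models commute with such a base change \cite[7.2, Corollary 2]{BLR}. Composing with an Abel--Jacobi map, we thus get a point of the N\'eron model of $J'$ over this ring. Since $s$ is a differential on that model,
$$b\,s_i(bt)\in\mathbb A\cap\mathcal O[[t]]_{(\pi)}=\mathcal O[[t]].$$
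This proves \eqref{fin}.

Now put $\rho(X)=\Delta(a+X)\,s_1(X)\cdots s_d(X)$. The function $(s/\dd x)^N$ descends to $C$, and $\rho^N$ is $\Delta^N$ times its norm to $\overline K(x)$. On the affine line, the divisor of $\rho^N$ is
$$N\bigl(x_*E(s)+\dv\Delta-x_*\mathrm{Ram}\bigr),$$
where $\mathrm{Ram}$ is the ramification divisor of $x$ on $C$. We have $\dv\Delta\ge x_*\mathrm{Ram}$ there. So $\rho$ is a nonzero polynomial of degree at most $n_1=2g-2+\deg\Delta$. Its roots include, with multiplicity, the finite values $x(P)-a$ for $P$ in $E(s)$.

By \eqref{fin}, the coefficients of $\rho$ are bounded by $\|s\|_v^d|b|_v^{-n_1-d}$ at finite places. By \eqref{arch}, they are bounded by $\|s\|_v^d\exp(\ell^{O(1)})$ at infinite places. Hence the projective height of $\rho$ is at most
$$d\,\lambda(s)+(n_1+d)h(b)+\ell^{O(1)}.$$
By Mahler's inequality, the sum of the heights of the roots exceeds this by at most $\log(n_1+1)$. Translating the roots by $a$ adds at most $n_1\log(2a)$.
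\end{proof}

\subsection{Averaging over the eigenspaces}

We use two known results. Arakelov degrees are divided by $[L:\Q]$.
\begin{itemize}
\item \emph{Bost's bound} (see \cite[Appendix]{GR}). The Faltings height of a semistable abelian variety of dimension $g'$ is at least $-\frac12g'\log(2\pi^2)$. In our notation, $\widehat{\deg}\,\mathcal E\ge-2g'$.
\item \emph{The absolute Siegel lemma} \cite{RT}. A Hermitian vector bundle $\mathcal V$ of rank $r$ over $\mathcal O_L$ has a nonzero vector $s$ over $\overline K$ with $\lambda(s)\le-\widehat{\deg}\,\mathcal V/r+r$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{height}]
We may assume $N\ge2$. Put $\mathcal E_j=\mathcal E\cap V_j$. The group $\mu_N$ preserves $\mathcal E$ and the Hermitian norms. So the $\mathcal E_j$ are orthogonal at infinite places, and the projectors onto the $V_j$ show that $N\mathcal E\subset\bigoplus\mathcal E_j\subset\mathcal E$. Hence
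$$\sum_j\widehat{\deg}\,\mathcal E_j\ge\widehat{\deg}\,\mathcal E-g'\log N\ge-g'(2+\log N).$$
Choose $s^{(j)}\in V_j$ by the Siegel lemma, and put
$$\lambda_j=\lambda(s^{(j)})+c_0/d,\qquad c_1=2+\log N+g+c_0/d.$$
Then $\sum r_j\lambda_j\le g'c_1\le Ngc_1$. Proposition \ref{key} shows that every $\lambda_j\ge0$. Since $r_j\ge g/2$, we get $\sum\lambda_j\le2Nc_1$.

So more than half of the classes $j\in\Z/N$ satisfy $\lambda_j\le4c_1$, and for these $\hgt E(s^{(j)})\le4dc_1$. Two such classes $i,j$, possibly equal, have sum $1$. Then
$$z=\bigl[E(s^{(i)})+E(s^{(j)})-2\dv\dd x\bigr].$$
The divisor of $\dd x$ is supported on $Z$, whose height is $\ell^{O(1)}$. Proposition \ref{RR}(b), applied to this divisor plus $kO$, bounds $\hgt E_z$.
\end{proof}

\subsection{Torsion test}

\noindent\alg{TorsionTest}\\
\textsf{Input:} A divisor over a number field, with class $z$, and an integer $N\ge1$.\\
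\textsf{Output:} ``True'' if $Nz=0$, and ``False'' otherwise.
\begin{enumerate}
\item Compute $E_z$, and then $E_{Nz}$ by binary doubling and addition, reducing after each operation.
\item If a reduced divisor is longer than Theorem \ref{height} allows for a class of order at most $N$ over this field, stop and return ``False''.
\item Return ``True'' if $E_{Nz}=0$, and ``False'' otherwise.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{test}]
Each reduced divisor has degree at most $g$ and is rational over the given field. A bound on its height therefore gives a polynomial bound on its bit length. If $Nz=0$, every multiple of $z$ has order at most $N$, so step 2 never stops the computation. In all cases there are $O(1+\log N)$ operations on data of polynomial length. Each takes polynomial time by Proposition \ref{RR}(c).
\end{proof}

\section{Computing the Torsion Points}

\subsection{Degree, order and height}

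Let $p_1=\ell^{O(1)}$ be the first admissible prime. Let $n=\ell^{O(1)}$ be the bound for $\#T$ given by Theorem \ref{sieve} at $p_1$, and put $N=N_1\cdots N_n$, computed at $p_1$. Then $\log N=\ell^{O(1)}$.

\begin{prop}\label{apriori}
Every $P\in T$ satisfies $[K(P):K]\le n$, $\ N[eP-D]=0$ and $h(x(P))\le\ell^{O(1)}$.
\end{prop}

\begin{proof}
The set $T$ is Galois stable, which bounds the degree. We saw that $P\in\mathcal C(W_m)$ for some $m\le n$, and the torsion of $J(W_m)$ injects into $J(\F_{q^m})$. So $N$ kills $z=[eP-D]$.

By Theorem \ref{height}, $eP$ is equivalent to a divisor $E=D+E_z-kO$ whose points have height $\ell^{O(1)}$. We may assume that $P$ lies neither in $Z$ nor in the support of $E$. Take a basis $f_0,\dots,f_r$ of $\mathcal L(E)$ as in Proposition \ref{RR}(a). Since $g\ge1$ and $\deg E=e\ge1$, we have $r<e$.

Some nonzero combination of the $f_i$ vanishes at $P$ to order $e$, and $x-x(P)$ is a local parameter there. So the Wronskian $\det(\partial_x^jf_i)_{0\le i,j\le r}$ vanishes at $P$. It is a nonzero function. Using $\partial_xy=-F_x/F_y$, we can write it as $u(x,y)/q(x)$ with degree and height $\ell^{O(1)}$. Then $x(P)$ is a root of the nonzero polynomial $\operatorname{Res}_y(u,F)$, which gives the height bound.
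\end{proof}

Put $\nu=n[K:\Q]$. By Proposition \ref{apriori} there is a $\tau=\ell^{O(1)}$ with the following property. For $P\in T$ with $x(P)\neq\infty$, the minimal polynomial of $x(P)$ over $\Z$ has degree at most $\nu$ and Euclidean norm at most $2^\tau$.

\subsection{Lifting}

\noindent\alg{Lift}\\
\textsf{Input:} An admissible prime $p$ and a point $\bar P\in U(\F_{q^m})$.\\
\textsf{Output:} A nonzero polynomial $u\in\Z[X]$.
\begin{enumerate}
\item Lift $\bar P$ to $P_1\in U(W_m)$. Choose $i\le g$ with $\beta_i(\bar P)\ne0$, and put $M=2\nu(\nu+\tau)+1$.
\item Compute the coordinate $I_i(P_1)$ modulo $p^M$. If it is not in $pW_m$, return $1$.
\item Solve $I_i(P_1)+\int_{P_1}^P\omega_i=0$ for $x(P)\in x(P_1)+pW_m$, modulo $p^M$.
\item Return the first vector of an LLL-reduced basis of the lattice
$$\{u\in\Z[X]:\ \deg u\le\nu,\ u(x(P))\equiv0\bmod p^M\}.$$
\end{enumerate}

\begin{prop}\label{lift}
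\alg{Lift} takes time $(\ell pm)^{O(1)}$. If a point $P\in T$ reduces to $\bar P$, then $u(x(P))=0$.
\end{prop}

\begin{proof}
The index $i$ exists because the canonical system has no base point. With $t=x(P)-x(P_1)$, the integral in step 3 equals
$$\beta_i(P_1)\,t+\sum_{k\ge2}a_kt^k/k,\qquad a_k\in W_m.$$
As $p>2$, this is an isometry of $pW_{m'}$ onto itself for every multiple $m'$ of $m$. So the equation has at most one solution in $p\overline W$. It has one exactly when $I_i(P_1)\in pW_m$, and the solution is then found digit by digit. A point of $T$ reducing to $\bar P$ is unramified and satisfies $I_i(P)=0$. It is therefore this solution.

For such a point, the minimal polynomial $u_0$ of $x(P)$ lies in the lattice. Thus LLL \cite{LLL} returns a polynomial $u$ of norm at most $2^{\nu+\tau}$, which is nonconstant since $2^{\nu+\tau}<p^M$. The integer $\operatorname{Res}(u,u_0)$ is divisible by $p^M$. By Hadamard's inequality its absolute value is at most $2^{2\nu(\nu+\tau)}<p^M$. So it is zero, and $u_0$ divides $u$. The cost follows from Proposition \ref{coleman}.
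\end{proof}

\subsection{The main algorithm}

A point $P\in T$ outside $Z$ can fail to lie in $U(\overline W)$ only if $x(P)$ or $1/\Delta(x(P))$ is not integral at some place above $p$. The number of such primes $p$ is at most
$$\nu\bigl(h(x(P))+h(\Delta(x(P)))\bigr)/\log2.$$
By Proposition \ref{apriori}, this is less than some $\kappa=\ell^{O(1)}$ for all such $P$.

\medskip
\noindent\alg{TorsionPoints}\\
\textsf{Input:} A number field $K$, a polynomial $F$ and a divisor $D$.\\
\textsf{Output:} The set $T$, as a list of Galois orbits.
\begin{enumerate}
\item Prepare $D,\omega,\eta$ as in Section 1.1. Compute $n,N,\nu,\tau,\kappa$. Start a list of candidates with the points of $Z$.
\item For each of the first $\kappa$ admissible primes $p$:
\begin{enumerate}
\item Compute $G$ by \alg{Sieve}, with $M$ as in the proof of Theorem \ref{sieve}.
\item For one point $\bar P$ in each Frobenius orbit of points of $U$ above the roots of $G$, compute $u=\alg{Lift}(p,\bar P)$. Add the points of $C$ above the roots of $u$ to the list.
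\end{enumerate}
\item Return the candidates $P$ for which \alg{TorsionTest}$([eP-D],N)$, run over $K(P)$, returns ``True''.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Every point returned lies in $T$ by Theorem \ref{test}.

Conversely, let $P\in T$. If $P\in Z$, it is a candidate. Otherwise $P\in U(\overline W)$ for at least one prime of step 2, by the choice of $\kappa$. By Theorem \ref{sieve} its reduction lies above a root of $G$. So a conjugate of $P$ over $K$ reduces to one of the chosen points $\bar P$, and this conjugate is also in $T$. By Proposition \ref{lift}, the corresponding $u\in\Z[X]$ vanishes at its $x$-coordinate, hence at $x(P)$. Thus $P$ is a candidate, and it passes step 3 by Proposition \ref{apriori}.

The primes used, the degrees of the polynomials $G$, and the number and residue degrees of the points $\bar P$ are all $\ell^{O(1)}$. Berlekamp's algorithm factors polynomials over these finite fields deterministically in time $\ell^{O(1)}$, since the characteristic is $\ell^{O(1)}$. Each $u$ has polynomial length, so there are polynomially many candidates, each of polynomial length. Theorems \ref{sieve} and \ref{test} and Proposition \ref{lift} bound the remaining work.
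\end{proof}

\textbf{Example.} Let $\Psi\in K[x]$ be squarefree of degree at least $5$, and let $C$ be the curve $y^2=\Psi(x)$, with involution $\iota$. We ask for all $a\in\overline K$ with $\Psi(a)\ne0$ such that
$$\int\Bigl(\frac1{x-a}+\Theta(x)\Bigr)\frac{\dd x}{\sqrt{\Psi(x)}}$$
is elementary for some polynomial $\Theta$ of degree less than $g$. The only poles of the integrand are simple poles, with opposite residues, at the points $P,\iota P$ above $a$. If the integral is elementary, then $P-\iota P$ is torsion \cite{Tra}. Conversely, if $k(P-\iota P)=\dv w$ with $k\ge1$, a multiple of $\dd w/w$ differs from $\dd x/((x-a)y)$ by a holomorphic form, which gives $\Theta$. Since $P-\iota P\sim2P-x^*\infty$, Theorem \ref{main} with $D=x^*\infty$ finds all such $a$ in polynomial time.

\section{Conclusion}

The torsion points on a curve can be computed in deterministic polynomial time, uniformly in the genus and the number field. The proof rests on two estimates: the sieve polynomial has polynomial degree, and torsion classes have reduced divisors of small height. We have not optimised the exponents, which are large, and the algorithm has not been implemented. It certifies a common multiple of the orders of the points, but extracting the exact orders may require factoring that multiple. Finally, it treats one divisor $D$ at a time. Baker and Poonen \cite{BP} showed that a curve has only finitely many torsion packets with more than two points. Listing all of them in polynomial time would seem to need a sieve on $C\times C$ and a version of Coleman's theorem for pairs of points.

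\end{document}
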